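\documentclass[10pt]{article}
\title{A quadratic Behrend function and the lines on an arbitrary smooth quintic threefold}
\author{Claude}
\date{Autonomous unpublished manuscript}
\usepackage{amsmath,amssymb,amsthm,fullpage,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\A}{\mathbb{A}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\GW}{\operatorname{GW}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\Gr}{\operatorname{Gr}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\CF}{\operatorname{CF}}
\newcommand{\CC}{\operatorname{CC}}
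\newcommand{\Lag}{\operatorname{Lag}}
\newcommand{\Ob}{\operatorname{Ob}}
\newcommand{\rk}{\operatorname{rank}}
\newcommand{\tCH}{\widetilde{\operatorname{CH}}}
\newcommand{\vir}{\mathrm{vir}}
\newcommand{\q}[1]{\langle #1\rangle}

\begin{document}
\maketitle

\begin{abstract}
We prove a quadratic version of Behrend's theorem over any field $k$ of characteristic zero. To a scheme $X$ with an oriented symmetric obstruction theory, such as an oriented moduli space of sheaves on a Calabi--Yau threefold, we attach a constructible function $x\mapsto\nu_X(x)\in\GW(k(x))$. It is \'etale local and its rank is Behrend's function. If $X$ is projective, then its Euler integral is the virtual degree of $X$ in $\GW(k)$.

The main step is a quadratic version of the theorems of MacPherson and Kashiwara. We construct an isomorphism from constructible functions with values in Grothendieck--Witt groups to Lagrangian Chow--Witt cycles, and prove an index formula for it.

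As an application, the type of a line extends to a weight $\nu_F$ on the scheme $F$ of lines of any smooth quintic threefold, and
\[\int_F\nu_F\,d\chi=1445\q1+1430\q{-1}\in\GW(k).\]
\end{abstract}

\section{Introduction}

The $2875$ lines on a general quintic threefold have a count in the Grothendieck--Witt ring $\GW(k)$, and its value is $1445\q1+1430\q{-1}$ \cite{Le19,Pa}. Pauli showed that the contribution of a line to this count is its \emph{type}, which can be read off from the geometry of the quintic along the line \cite{Pa}. On a special quintic the lines may move in singular and non-reduced families, and it is no longer clear what a line should contribute. Pauli treats the Fermat quintic by deforming it, and conjectures that $\A^1$-Euler numbers always split into local indices at the distinguished varieties of the zero locus \cite[\S5.1]{Pa}.

For the integer count there is a complete answer which needs no deformation. The scheme of lines carries a symmetric obstruction theory, as do the moduli spaces of Donaldson--Thomas theory on a Calabi--Yau threefold. Behrend proved that the virtual degree of any proper scheme with such an obstruction theory is an Euler characteristic weighted by a local invariant \cite{Be}. This is the result that opened Donaldson--Thomas theory to cut and paste arguments. Levine has constructed virtual classes in Chow--Witt groups \cite{Le21}, so that the virtual degree lifts to $\GW(k)$ once an orientation is chosen. In this paper we prove Behrend's theorem for this lift.

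Throughout, $k$ is a field of characteristic zero, a variety is a reduced separated $k$-scheme of finite type, and $\HH=\q1+\q{-1}$. We write $\chi(Y)\in\GW(k)$ for the $\A^1$-Euler characteristic of a smooth proper variety and $\chi_c$ for its additive extension to all varieties \cite{Le20,ABOWZ}.

\begin{definition}
A \emph{diagonal form} on a variety $S$ is a finite sum $\sum n_j\q{u_j}$ with $n_j\in\mathbb Z$ and $u_j\in\OO(S)^\times$. A \emph{constructible function} $\varphi$ on a scheme $X$ of finite type assigns an element $\varphi(x)\in\GW(k(x))$ to every point $x\in X$, closed or not, such that $X$ has a finite partition into smooth locally closed subvarieties on each of which $\varphi$ is given by a diagonal form. We denote the group of constructible functions by $\CF(X)$.
\end{definition}

We first need to integrate such functions.

\begin{theorem}\label{thm:integral}
There is a unique family of homomorphisms $\CF(X)\to\GW(k)$, $\varphi\mapsto\int_X\varphi\,d\chi$, which is compatible with extension by zero along immersions and has the following property. If $Y$ is smooth and proper, and $Y'\to Y$ is a double cover with smooth branch divisor $B$ obtained by adjoining a square root of a rational function $u$, then
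\begin{equation}\label{eq:cover}
\int_{Y\setminus B}\q u\,d\chi=\q2\chi(Y')-\chi(Y).
\end{equation}
The integral is $\GW(k)$-linear, it satisfies $\int_X1\,d\chi=\chi_c(X)$, and on a closed point $x$ it is $\Tr_{k(x)/k}$.
\end{theorem}

In \eqref{eq:cover} the function $\q u$ is defined on $Y\setminus B$ because $u$ is locally a unit times a square there.

Recall that a perfect obstruction theory $E\to L_X$ is \emph{symmetric} if it comes with an isomorphism $\theta:E\to E^\vee[1]$ such that $\theta^\vee[1]=\theta$. An \emph{orientation} is an isomorphism of $\det E$ with the square of a line bundle. Our main result is the following.

\begin{theorem}\label{thm:main}
Let $X$ be a quasi-projective $k$-scheme with an oriented symmetric obstruction theory. These data determine a function $\nu_X\in\CF(X)$ with the following properties.
\begin{enumerate}
\item If $X$ is projective, then
\[\deg[X]^{\vir}=\int_X\nu_X\,d\chi\in\GW(k).\]
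\item The function $\nu_X$ commutes with \'etale base change and with extension of $k$. Its rank is Behrend's function.
\item If $x$ is an isolated point of $X$, then $\Tr_{k(x)/k}\nu_X(x)$ is the contribution of $x$ to the virtual degree. If $X$ is smooth of dimension $d$ at $x$, then $\nu_X(x)=(-1)^d\q{\delta(x)}$, where $\delta$ is the discriminant of the orientation, defined in \S\ref{sec:nu}.
\end{enumerate}
\end{theorem}

There is no hypothesis on the singularities of $X$. The theorem applies to any orientation on a Donaldson--Thomas or stable pair moduli space of a Calabi--Yau threefold \cite{BF08}. It attaches to every constructible subset $Z\subset X$ a local index $\int_Z\nu_X\,d\chi\in\GW(k)$. This index is additive in $Z$ and depends only on a neighborhood of $Z$. In particular, we obtain quadratic Donaldson--Thomas invariants of moduli spaces which are not proper. For lines we get the following.

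\begin{corollary}\label{cor:lines}
Let $\{f=0\}\subset\PP^4$ be any smooth quintic threefold and let $F$ be its scheme of lines. The equation $f$ determines a function $\nu_F\in\CF(F)$ which is equal to the type at every simple isolated line, and
\[\int_F\nu_F\,d\chi=1445\q1+1430\q{-1}.\]
\end{corollary}

On the Fermat quintic, $375$ lines have weight $\q1$ and all other lines have weight $-\HH$. We also show that the dynamic local indices which Pauli finds for the Fermat quintic do not exist for sections in general (Proposition~\ref{prop:counter}).

Theorem~\ref{thm:main} rests on a result about constructible functions which does not mention obstruction theories. For a smooth variety $M$, let $\Lag(M)$ be the group of Chow--Witt cycles of dimension $\dim M$ on $T^*M$, twisted by $\Omega_M$, which are supported on finitely many conormal varieties.

\begin{theorem}\label{thm:CC}
For every smooth variety $M$ there is an isomorphism
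\[\CC:\CF(M)\xrightarrow{\ \cong\ }\Lag(M).\]
It commutes with \'etale pullback, closed embeddings and extension of $k$, and its rank is the classical characteristic cycle. If $\varphi$ vanishes outside a closed subset which is proper over $k$, then
\begin{equation}\label{eq:index}
\int_M\varphi\,d\chi=\deg0^!\CC(\varphi),
\end{equation}
where $0^!$ is intersection with the zero section.
\end{theorem}

Classically, $\CC$ can be defined by sending local Euler obstructions to conormal varieties, and it is governed by integration along fibers \cite{Mac,Ke}. Neither description is available here. The coefficient of a Chow--Witt cycle along one conormal variety may have residues, which are cancelled only by the other components (Example~\ref{ex:umbrella}). Moreover, Fubini's theorem fails for the integral (Remark~\ref{rem:fubini}). We start instead from an idea of Ginzburg \cite{Gi} and Schmid--Vilonen \cite{SV}, who obtain the characteristic cycle of an open set $\{g\neq0\}$ as a limit of graphs of multiples of $dg/g$. The quadratic limit depends on the orders of vanishing of $g$ modulo squares. The point of our construction is that one can keep all these orders square across a blowup.

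Several earlier results are close to ours. In rank, Theorems~\ref{thm:main} and~\ref{thm:CC} are due to Behrend \cite{Be}, MacPherson \cite{Mac} and Kashiwara \cite{Ka}. For real varieties, Pennaneac'h identified algebraically constructible functions with algebraically constructible Lagrangian cycles \cite{Pe}, which is the analogue for signatures of the isomorphism in Theorem~\ref{thm:CC}. Azouri \cite{Az} and Jin--Sun--Yang \cite{JSY} extended the motivic Euler class and the Gauss--Bonnet formula to singular varieties. This corresponds to the zero-cycle of the constant function $1$. Our use of weak factorization follows Aluffi \cite{Al} and Azouri. Bachmann and Wickelgren compute contributions of non-isolated zeros for excess and residual intersections \cite{BW1,BW2}, and Levine and Viergever compute quadratic Donaldson--Thomas invariants by localization \cite{LV}. Espreafico and Walcher \cite{EW} define arithmetic Donaldson--Thomas invariants by applying $\chi_c$ to virtual motives. We do not claim that those agree with the invariants defined here.

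\section{Lagrangian cycles}

\subsection{Chow--Witt groups}

For a separated scheme $Z$ of finite type and a virtual vector bundle $v$ of rank $r$, we write $\tCH(Z,v)$ for the homological Chow--Witt group $\tCH_r(Z,\det v)$. Its elements are represented by finitely many coefficients
\[\alpha_z\in\GW\bigl(k(z),\omega_{k(z)/k}\otimes\det v\bigr)\]
at points $z$ of dimension $r$, whose residues cancel. The twist matters only up to squares of line bundles. We use the following standard facts \cite{Fa,Fe,DJK}.
\begin{enumerate}
\item[(C1)] There are proper pushforwards. There are Gysin maps $f^!:\tCH(Z,v)\to\tCH(f^{-1}Z,v+T_f)$ if $f$ is smooth, and also if $f$ is any morphism of smooth varieties and $Z$ is closed in its target. Both operations are functorial, and they commute in transversal cartesian squares.
\item[(C2)] Pullback to a torsor under a vector bundle is an isomorphism. For a vector bundle its inverse is $0^!$.
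\item[(C3)] If $\dim Z\le r$, then there are no boundaries and $\tCH(Z,v)$ is a group of cycles. Such a class is determined by its coefficients at generic points, and compatible classes on an open cover glue.
\end{enumerate}
A smooth variety $Y$ has a fundamental class $[Y]\in\tCH(Y,T_Y)$. By matching a basis of $T_Y$ with the dual basis of $\Omega_Y$, we also regard it as an element of $\tCH(Y,\Omega_Y)$.

\subsection{Direct images}

A closed conic subset $\Sigma\subset T^*M$ is \emph{isotropic} if the Liouville form vanishes on its smooth subvarieties. Equivalently, $\Sigma$ lies in a finite union of conormal varieties $T_Z^*M$ \cite{Ke}. In this case $\dim\Sigma\le\dim M$, and the components of dimension $\dim M$ are conormal varieties. Thus
\[\Lag(M)=\bigcup_{\Sigma\text{ isotropic}}\tCH(\Sigma,\Omega_M).\]
By (C3), equality in $\Lag(M)$ can be checked locally on $M$. Note that $\Lag(\Spec k)=\GW(k)$.

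A morphism $f:Y\to M$ of smooth varieties gives maps
\[T^*Y\xleftarrow{\ f_d\ }Y\times_MT^*M\xrightarrow{\ f_\pi\ }T^*M.\]
The virtual tangent bundle of $f_d$ is $f^*\Omega_M-\Omega_Y$. If $\Lambda\in\Lag(Y)$ lies over a closed subset of $Y$ which is proper over $M$, we put
\[f_*\Lambda=f_{\pi*}f_d^!\Lambda.\]
The two Liouville forms have the same pullback to $Y\times_MT^*M$. By generic smoothness, $f_\pi f_d^{-1}$ therefore preserves isotropic subsets, and $f_*\Lambda\in\Lag(M)$.

For a second morphism $g:M\to N$, the variety $Y\times_NT^*N$ is the transversal fiber product of $Y\times_MT^*M$ and $M\times_NT^*N$ over $T^*M$. So (C1) gives $(gf)_*=g_*f_*$. Likewise, $f_*$ commutes with \'etale base change on $M$. For $M=\Spec k$ we have $f_*=\deg0^!$. For a closed embedding, $f_*$ is pullback along $\Omega_M|_Y\to\Omega_Y$, and we write $[T_Y^*M]=f_*[Y]$.

\subsection{Local coordinates}

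Let $x_1,\dots,x_n$ be \'etale coordinates on $Y$ and let $\xi_1,\dots,\xi_n$ be the corresponding fiber coordinates on $T^*Y$. For $I\subset\{1,\dots,n\}$, let $T_I$ be the conormal bundle of $\{x_i=0:i\in I\}$. It has \'etale coordinates $y_1,\dots,y_n$, where $y_i=\xi_i$ for $i\in I$ and $y_i=x_i$ otherwise. By the description of $f_*$ for a closed embedding, the class $[T_I]$ has coefficient $\q1$ with respect to the generator
\begin{equation}\label{eq:generator}
(dy_1\wedge\dots\wedge dy_n)\otimes(dx_1\wedge\dots\wedge dx_n)
\end{equation}
of the twist. This does not depend on the order of the coordinates.

\section{Definition of the characteristic cycle}

\subsection{The cycle of a normal crossing pair}

Let $Y$ be smooth of pure dimension $n$, let $D=\bigcup D_i$ be a simple normal crossing divisor, and let $\alpha$ be a diagonal form on $U=Y\setminus D$. Choose positive integers $m=(m_i)$. Assume for the moment that $\sum m_iD_i$ has a global equation $g$. Let
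\[\Gamma^\circ=\{(y,-t^2\,(dg/g)_y,\,t):y\in U,\ t\neq0\}\subset T^*Y\times\A^1\]
and let $\Gamma$ be its closure. Since $\Gamma^\circ\cong U\times\mathbb G_m$, we have a class $\alpha[\Gamma^\circ]\in\tCH(\Gamma^\circ,\Omega_Y+\OO)$.

\begin{lemma}\label{lem:local}
The class $\alpha[\Gamma^\circ]$ extends uniquely to $\Gamma$. The restriction $\Lambda_m(Y,D,\alpha)$ of this extension to $t=0$ lies in $\Lag(Y)$ and does not depend on $g$. If $D=\{x_1\cdots x_r=0\}$ in \'etale coordinates and $u=w\prod_{i\le r}x_i^{a_i}$ with $w$ a unit on $Y$, then
\begin{equation}\label{eq:local}
\Lambda_m(Y,D,\q u)=\sum_{I\subset\{1,\dots,r\}}\Bigl\langle w\prod_{i\le r,\ i\notin I}x_i^{a_i}\ \prod_{i\in I}m_i(-m_i\xi_i)^{a_i}\Bigr\rangle[T_I].
\end{equation}
\end{lemma}

\begin{proof}
Multiplying $g$ by a unit $h$ translates $\Gamma$ by $-t^2dh/h$. This is an automorphism of $T^*Y\times\A^1$ which respects the classes and is the identity at $t=0$. So by (C3) we may work locally and assume that $g=\prod x_i^{m_i}$ and $\alpha=\q u$. Then $\Gamma$ is given by
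\[x_i\xi_i=-m_it^2\quad(i\le r),\qquad\xi_j=0\quad(j>r).\]
Thus $\Gamma\setminus\Gamma^\circ$ is the fiber over $t=0$, which is $\bigcup_IT_I$. At a generic point of $T_I$ the functions $y_1,\dots,y_n,t$ are \'etale coordinates on $\Gamma$. For $i\in I$ we have, modulo $dt$,
\[x_i=-m_it^2/\xi_i,\qquad dx_i=m_it^2\xi_i^{-2}\,d\xi_i.\]
Substitute this in $\q u\,dx_1\wedge\dots\wedge dx_n$ and discard squares. With respect to \eqref{eq:generator}, the coefficient becomes the expression in \eqref{eq:local}, which is the class of a unit at this generic point. So its residue vanishes and the class extends. The extension is unique by (C3). Since $\Gamma\to\A^1$ is smooth at this point, restricting to $t=0$ gives \eqref{eq:local}.
\end{proof}

The cycles of Lemma~\ref{lem:local} glue, so $\Lambda_m(Y,D,\alpha)$ is defined without assuming that $g$ exists globally. It is additive in $\alpha$ and depends only on the values of $\alpha$ at the generic points of $Y$. We write $\Lambda(Y,D,\alpha)$ if all $m_i$ are $1$. Formula \eqref{eq:local} shows that
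\begin{equation}\label{eq:squares}
\Lambda_m(Y,D,\alpha)=\Lambda(Y,D,\alpha)\quad\text{if all $m_i$ are squares.}
\end{equation}

\begin{lemma}\label{lem:push}
Let $f:Y'\to Y$ be a proper morphism of smooth $n$-dimensional varieties which is finite \'etale over $U$. Assume that $D'=f^{-1}(D)$ is a simple normal crossing divisor, and write $f^*\sum m_iD_i=\sum m_j'D_j'$. Let $\alpha'$ be a diagonal form on $Y'\setminus D'$ whose trace is generically equal to $\alpha$. Then
\[f_*\Lambda_{m'}(Y',D',\alpha')=\Lambda_m(Y,D,\alpha).\]
\end{lemma}

\begin{proof}
We may assume that $g$ exists, and we use $f^*g$ to define $\Gamma'\subset T^*Y'\times\A^1$. Apply $f_{\pi*}f_d^!$, with the extra factor $\A^1$, to the extension of $\alpha'[\Gamma'^\circ]$. The result is a class of dimension $n+1$.

Over $t\ne0$ everything lies over $U$. There $f_d$ is an isomorphism and $\Gamma'^\circ\to\Gamma^\circ$ is finite \'etale, so the class is $\alpha[\Gamma^\circ]$. Over $t=0$ its support is contained in the image under $f_\pi f_d^{-1}$ of an isotropic set, and so has dimension at most $n$. By (C3), the class is therefore the extension of $\alpha[\Gamma^\circ]$. Now restrict to $t=0$, which commutes with $f_{\pi*}f_d^!$ by (C1).
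\end{proof}

\subsection{Independence of the compactification}

Let $g:S\to M$ be any morphism of smooth varieties, with $S$ of pure dimension $n$. A \emph{good compactification} of $g$ is a proper morphism $f:Y\to M$ extending $g$, where $Y$ is smooth, $S\subset Y$ is open and dense, and $D=Y\setminus S$ is a simple normal crossing divisor. Good compactifications exist by the theorems of Nagata and Hironaka.

\begin{proposition}\label{prop:independent}
For a diagonal form $\alpha$ on $S$, the cycle
\[\CC(S\to M,\alpha):=(-1)^nf_*\Lambda(Y,D,\alpha)\in\Lag(M)\]
does not depend on the good compactification.
\end{proposition}

\begin{proof}
Every good compactification is the restriction of a good compactification over a fixed smooth completion of $M$. So we may assume that $M$ is proper.

We use weak factorization \cite[Theorem 0.3.1 and the remarks following it]{AKMW}. It says that two smooth proper varieties containing $S$ with simple normal crossing complement are connected by a chain of blowups and blowdowns through varieties of the same kind. The centers are smooth and irreducible, lie in the boundary, and have normal crossings with it. Every variety in the chain maps to one of the two ends, and hence to $M$. It therefore suffices to prove
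\[\pi_*\Lambda(Y',D',\alpha)=\Lambda(Y,D,\alpha)\]
for one such blowup $\pi:Y'\to Y$.

Let $D_1,\dots,D_r$ be the components of $D$ which contain the center, so that $r\ge1$. Put
\[m_1=(4r-5)^2,\qquad m_2=\dots=m_r=16,\]
and $m_i=1$ for the remaining components. In $\pi^*\sum m_iD_i$ the strict transforms keep their multiplicities, and the exceptional divisor has multiplicity
\[(4r-5)^2+16(r-1)=(4r-3)^2.\]
So all multiplicities on $Y$ and on $Y'$ are nonzero squares. The claim follows from Lemma~\ref{lem:push} and \eqref{eq:squares}.
\end{proof}

We extend the definition to $S$ of mixed dimension by summing over components. It commutes with \'etale base change on $M$ and with extension of $k$. If $h:M\to N$ is proper, then a good compactification over $M$ is also one over $N$, and so
\begin{equation}\label{eq:functorial}
h_*\CC(S\to M,\alpha)=\CC(S\to N,\alpha).
\end{equation}
The same holds if $h$ is only proper on the closure of the image of $S$.

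\subsection{Additivity}

\begin{lemma}\label{lem:additive}
If $T\subset S$ is a smooth closed subvariety, then
\[\CC(S\to M,\alpha)=\CC(S\setminus T\to M,\alpha)+\CC(T\to M,\alpha|_T).\]
\end{lemma}

\begin{proof}
We may assume that $S$ and $T$ are irreducible, and we use induction on the codimension of $T$. By embedded resolution, choose a good compactification $(Y,D)$ in which the closure $\bar T$ is smooth and transversal to all strata of $D$.

Suppose that $T$ is a divisor, and choose coordinates with $\bar T=\{x_{r+1}=0\}$. Apply \eqref{eq:local} to $D\cup\bar T$, where $a_{r+1}=0$ and $m_{r+1}=1$. Separating the terms according to whether $r+1\in I$ gives
\[\Lambda(Y,D\cup\bar T,\alpha)=\Lambda(Y,D,\alpha)+i_*\Lambda(\bar T,D\cap\bar T,\alpha|_T),\]
where $i:\bar T\to Y$ is the inclusion. Multiply by $(-1)^n$ and push forward to $M$.

Now let the codimension be at least $2$. By \eqref{eq:functorial} we may take $M=Y$. The claim is then local on $Y$, so we may assume that $T$ lies in a smooth divisor $H\subset S$. Omitting $M$ and $\alpha$ from the notation, the case of divisors gives
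\[\CC(S)=\CC(S\setminus H)+\CC(H),\qquad\CC(S\setminus T)=\CC(S\setminus H)+\CC(H\setminus T).\]
By induction, $\CC(H)=\CC(H\setminus T)+\CC(T)$.
\end{proof}

It follows that $\CC(S)=\sum\CC(S_i)$ for every finite partition of $S$ into smooth locally closed subvarieties $S_i$. Indeed, by Noetherian induction there is a filtration of $S$ by closed subsets whose successive differences are smooth and each lie in a single $S_i$. Lemma~\ref{lem:additive} expresses both sides as the sum over these differences.

\begin{definition}\label{def:CC}
Let $X\to M$ be a morphism from a variety to a smooth variety, and let $\varphi\in\CF(X)$ be given by diagonal forms $\alpha_S$ on the pieces $S$ of a partition. We put
\[\CC(X\to M,\varphi)=\sum_S\CC(S\to M,\alpha_S).\]
For $X=M$ this is the \emph{characteristic cycle} $\CC(\varphi)$. For $M=\Spec k$ it is the \emph{Euler integral} $\int_X\varphi\,d\chi$.
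\end{definition}

This is well defined. We have just seen that the sum is unchanged by refining the partition. On a common refinement, two presentations of $\varphi$ agree at the generic point of each piece, and $\CC(S\to M,\alpha)$ depends only on this generic value.

\section{The Euler integral is equal to the index}

\subsection{Proof of Theorem~\ref{thm:integral}}

Linearity, compatibility with immersions, and the value on closed points are immediate from Definition~\ref{def:CC}.

Let $Y$ be smooth and proper of dimension $n$. Then $\int_Y1\,d\chi=(-1)^n\deg e(\Omega_Y)$, where $e$ is the Chow--Witt Euler class. By \cite{Le20}, we have $e(\Omega_Y)=(-1)^ne(T_Y)$ and $\deg e(T_Y)=\chi(Y)$. So the integral is $\chi(Y)$. Since classes of smooth proper varieties generate the Grothendieck group of varieties, $\int_X1\,d\chi=\chi_c(X)$ for all $X$.

To prove \eqref{eq:cover}, let $\pi:Y'\to Y$ be the double cover. It suffices to show
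\begin{equation}\label{eq:covercycle}
(-1)^n\pi_*[Y']=\q2\bigl(\CC(1_Y)+\CC(\q u1_{Y\setminus B})\bigr)
\end{equation}
and to push forward to a point. This identity is local on $Y$, so we may assume that $u$ is an equation for $B$. The trace of $\q1$ is $\q2+\q{2u}$, and $\pi^*(2B)=4B'$ for a divisor $B'$ which maps isomorphically to $B$. Lemma~\ref{lem:push} gives
\[\pi_*\Lambda_4(Y',B',\q1)=\Lambda_2(Y,B,\q2+\q{2u}).\]
By \eqref{eq:local}, the left side is $\pi_*[Y']+[T_B^*Y]$. The right side is
\[\q2[Y]+[T_B^*Y]+\q2\Lambda(Y,B,\q u).\]
This proves \eqref{eq:covercycle}.

For uniqueness, let $u$ be a unit on a smooth irreducible variety $S$, and choose a good compactification $Y$ of $S\to\Spec k$. If two boundary components along which $u$ has odd order meet, blow up their intersection. Then $u$ has even order along the exceptional divisor. After finitely many steps, the odd part $B$ of the divisor of $u$ is smooth. Now \eqref{eq:cover} determines the integral over $Y\setminus B$. This differs from the integral over $S$ by an integral over a variety of smaller dimension, and we conclude by induction.\qed

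\begin{remark}\label{rem:fubini}
Let $Y'\to\PP^1_{\mathbb Q}$ be the double cover $z^2=x^2+3$. The function $y\mapsto\chi(Y'_y)$, with the Euler characteristic taken over $k(y)$, is $\q2(1+\q u)$ off $B$ and $1$ on $B$. By \eqref{eq:cover} its integral is $\chi(Y')+(1-\q2)\chi(B)$. Up to sign, the Witt class of the second summand is the norm form of the quaternion algebra $(2,3)$, which is not zero. So Fubini's theorem fails.
\end{remark}

\subsection{Proof of Theorem~\ref{thm:CC}}

We have already seen that $\CC$ commutes with \'etale pullback and extension of $k$. Compatibility with closed embeddings and the index formula \eqref{eq:index} are special cases of \eqref{eq:functorial}.

The rank of $(-1)^n\Lambda(Y,D,\q u)$ is $(-1)^n\sum_I[T_I]$. By inclusion and exclusion, this is the classical characteristic cycle of $1_{Y\setminus D}$, with the normalization in which $1_Y$ corresponds to $(-1)^n[Y]$. The classical cycle commutes with proper direct images \cite{Gi,Ke}. Hence the rank of $\CC(\varphi)$ is the classical cycle of $\rk\varphi$.

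It remains to show that $\CC$ is bijective. If $S\subset M$ is smooth, irreducible and closed, and $\alpha$ is a diagonal form on $S$, then
\begin{equation}\label{eq:leading}
\CC(\alpha1_S)=(-1)^{\dim S}\alpha[T_S^*M].
\end{equation}

Let $\varphi\ne0$. A diagonal form which vanishes at a generic point vanishes in a neighborhood of it. So on a suitable open subset of $M$ we have $\varphi=\alpha1_S$ as in \eqref{eq:leading}, with $\alpha\neq0$ in $\GW(k(S))$. The function field of $T_S^*M$ is purely transcendental over $k(S)$, and therefore $\CC(\varphi)\neq0$.

For surjectivity, let $\Lambda\in\Lag(M)$ lie over a closed subset $Z\subset M$. We use Noetherian induction on $Z$. Choose a smooth irreducible open subset $S\subset Z$ over which the support of $\Lambda$ is contained in the vector bundle $T_S^*M$. By (C2), the restriction of $\Lambda$ over $S$ is pulled back from $S$. After shrinking $S$, it is therefore $\alpha[T_S^*M]$ for a diagonal form $\alpha$. By \eqref{eq:leading}, the cycle $\Lambda-(-1)^{\dim S}\CC(\alpha1_S)$ lies over $Z\setminus S$. It is a characteristic cycle by induction.\qed

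\section{The quadratic Behrend function and excess intersection}

\subsection{The obstruction cycle}

We recall the virtual class of \cite{Le21}, in the form of the construction of Behrend and Fantechi \cite{BF97}. Let $X$ be a closed subscheme of a smooth quasi-projective variety $M$, with normal cone $C=C_{X/M}$. Deformation to the normal cone over $\A^1=\Spec k[t]$ specializes $[M]$ to a class $[C]\in\tCH(C,T_M)$. The specialization is normalized to be restriction on classes which extend over $t=0$, and to be invariant under multiplication by $\q t$. For a regular embedding with $X$ smooth, $[C]$ is then the fundamental class of the normal bundle.

Let $E\to L_X$ be a perfect obstruction theory, and put $\Ob=h^1(E^\vee)$. Choose a presentation $E^\vee=[d:E_0\to E_1]$ by vector bundles and a chain map representing $E\to L_X$. The chain map induces a morphism $\phi:C\to E_1$. The map
\[C\times_XE_0\to E_1,\qquad(c,e)\mapsto\phi(c)+de,\]
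is a $T_M$-torsor over a closed $E_0$-invariant cone $C(E)\subset E_1$, and this cone depends neither on $M$ nor on the chain map \cite{BF97}. By (C2), the pullback of $[C]$ to $C\times_XE_0$ descends to a class $[C(E)]\in\tCH(C(E),E_0)$. The virtual class is
\[[X]^{\vir}=0^![C(E)]\in\tCH(X,E^\vee).\]
If $E$ is oriented of rank $0$ and $X$ is projective, it has a degree in $\GW(k)$. If $X$ is the zero scheme of a section of a vector bundle, with the usual obstruction theory, then $[X]^{\vir}$ is the localized Euler class.

We need to replace $E_1$ by any bundle which surjects onto $\Ob$. The following is the Chow--Witt version of \cite[Proposition 2.2]{Be}.

\begin{lemma}\label{lem:cone}
Let $V\to\Ob$ be a surjection from a vector bundle, and let $C_V\subset V$ be the preimage of the image of $C(E)$ in $\Ob$. There is a canonical cycle $[C_V]\in\tCH(C_V,V+E^\vee)$. It commutes with \'etale base change on $X$ and with pullback along surjections $V'\to V$ over $\Ob$. Moreover, $0^![C_V]=[X]^{\vir}$.
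\end{lemma}

\begin{proof}
Assume first that $X$ is affine, and choose a lift $\psi:V\to E_1$. Then $C_V=\psi^{-1}C(E)$. Put
\[W=\{(c,e,v)\in C\times_XE_0\times_XV:\phi(c)+de=\psi(v)\}.\]
Since $E_0\oplus V\to E_1$ is surjective, $W\to C$ is a torsor under a vector bundle of class $V+E^\vee$. On the other hand, $W\to C_V$ is a $T_M$-torsor. In particular $\dim C_V=\rk(V+E^\vee)$. We define $[C_V]$ as the class whose pullback to $W$ agrees with that of $[C]$. It is independent of the choices for the following reasons.

\emph{The chain map and $\psi$.} These range over an affine space. Joining two choices by a line and repeating the construction in this family gives a class on $C_V\times\A^1$. Its restrictions at $0$ and $1$ agree by (C2).

\emph{The presentation.} As $X$ is affine, two presentations are related by a quasi-isomorphism of complexes $[E_0\to E_1]\to[E_0'\to E_1']$. Then $E_0=E_1\times_{E_1'}E_0'$, so the two schemes $W$ are isomorphic over $C$ and $C_V$. The induced identification of twists is the determinant of the quasi-isomorphism.

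\emph{The embedding.} It suffices to compare $M$ with a product $M\times M'$. The deformation space for $M\times M'$ is smooth over the one for $M$. Its relative tangent bundle is $T_{M'}$, up to a rescaling by $t$ which the specialization ignores. Hence $C_{X/M\times M'}\to C_{X/M}$ is a $T_{M'}$-torsor which pulls back $[C_{X/M}]$ to $[C_{X/M\times M'}]$. Taking the chain map induced by the projection, we obtain the same class on $C_V$.

By (C3), the local classes glue for general $X$. They commute with \'etale base change, because an \'etale morphism to $X$ extends locally to an \'etale morphism to $M$. For a surjection $V'\to V$ we may take $W'=W\times_VV'$, which gives the compatibility with pullback.

For $V=E_1$ and $\psi=\mathrm{id}$ we have $W=C\times_XE_0$, and so $[C_{E_1}]=[C(E)]$. For general $V$, choose a vector bundle $V'$ which surjects onto the sheaf $V\times_{\Ob}E_1$. Then $0^![C_V]=0^![C_{V'}]=0^![C_{E_1}]$.
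\end{proof}

\subsection{Definition of the quadratic Behrend function}\label{sec:nu}

Now let $E$ be symmetric and oriented. The symmetry identifies $\Ob$ with $\Omega_X$, so we can take $V=\Omega_M|_X\subset T^*M$. Behrend proves that the cone $C_V\subset T^*M$ is then Lagrangian, and that its classical fundamental cycle is the characteristic cycle of his function \cite[\S4]{Be}. He works over $\mathbb C$, but both statements are geometric and hold over $k$ by the Lefschetz principle. The orientation removes $E^\vee$ from the twist, and $[C_V]$ becomes an element
\[\Lambda_X\in\Lag(M).\]

\begin{definition}
The \emph{quadratic Behrend function} of $X$ is $\nu_X=\CC^{-1}(\Lambda_X)$.
\end{definition}

On the smooth locus of $X$, the exact sequence $0\to T_X\to E_0\to E_1\to\Omega_X\to0$ and the orientation identify $\det T_X$ with $\det\Omega_X$ up to a square. Dual bases give a second such identification. The two differ by a local unit $\delta$, well defined up to squares, which we call the \emph{discriminant of the orientation}.

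\begin{proof}[Proof of Theorem~\ref{thm:main}]
The cycle $\Lambda_X$ vanishes over $M\setminus X$, and so does $\nu_X$ by Theorem~\ref{thm:CC}. We check that $\nu_X$ does not depend on $M$. For a closed embedding $i:M\to M'$, Lemma~\ref{lem:cone} says that the cycle for $M'$ is the pullback of $\Lambda_X$ along $\Omega_{M'}|_X\to\Omega_M|_X$. This is $i_*\Lambda_X$, and $\CC$ commutes with $i_*$.

To compare two arbitrary embeddings we may work locally, with closed subvarieties $\iota_j:M_j\to\A^{N_j}$ for $j=1,2$. Extend $\iota_2|_X$ to $h_1:M_1\to\A^{N_2}$ and $\iota_1|_X$ to $h_2:M_2\to\A^{N_1}$. Then $(\iota_1,h_1)$ and $(h_2,\iota_2)$ are closed embeddings into $\A^{N_1+N_2}$ which agree on $X$. So both embeddings give the same function.

If $X$ is projective, then Lemma~\ref{lem:cone} and \eqref{eq:index} give
\[\deg[X]^{\vir}=\deg0^!\Lambda_X=\deg0^!\CC(\nu_X)=\int_X\nu_X\,d\chi.\]
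This proves (1). Both $\Lambda_X$ and $\CC$ commute with \'etale base change and with field extensions. The statement about the rank follows from Theorem~\ref{thm:CC} and the result of Behrend recalled above. This proves (2).

For an isolated point, apply (1) and (2) to the corresponding connected component. Near a smooth point we may take $M=X$. Then $C_V$ is the zero section, and $\Lambda_X=\q\delta[X]$ by the definition of $\delta$. Formula \eqref{eq:leading} gives $\nu_X=(-1)^d\q\delta$.
\end{proof}

\begin{example}\label{ex:umbrella}
Let $X\subset\A^2$ be the critical locus of $x^2y$, oriented by dual bases. It is the line $L=\{x=0\}$ with an embedded point at the origin. Let $\xi,\eta$ be the fiber coordinates. The cycle $\Lambda_X$ is the specialization of the graph $\xi=2xy/t$, $\eta=x^2/t$. On this graph
\[d\xi\wedge dy=\frac{2y}{t}\,dx\wedge dy,\qquad d\xi\wedge d\eta=-\frac{4x^2}{t^2}\,dx\wedge dy,\]
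and the projection to the $(\xi,\eta)$-plane is generically the double cover $x^2=t\eta$. Hence
\[\Lambda_X=\q{2y}[T_L^*\A^2]+\bigl(\q{-2}+\q{-2\eta}\bigr)[T_0^*\A^2].\]
Neither summand is a cycle by itself. By \eqref{eq:local},
\[\CC(\q{2y}1_{L\setminus0})=-\q{2y}[T_L^*\A^2]-\q{-2\eta}[T_0^*\A^2].\]
So $\nu_X=-\q{2y}$ on $L\setminus0$ and $\nu_X(0)=\q{-2}$.
\end{example}

\subsection{Distinguished varieties}

The dynamic local index of a distinguished variety $Z$ in \cite{Pa} is the sum of the local indices of those zeros of a general deformation $\sigma+t\sigma_1+\cdots$ which tend to $Z$, and not to a smaller distinguished variety. A priori it lies in $\GW(k((t)))$. For the Fermat quintic it comes from $\GW(k)$ and is independent of the deformation. The residues in Example~\ref{ex:umbrella} prevent this in general.

\begin{proposition}\label{prop:counter}
The section $\sigma=(x^2,xyz)$ of the relatively orientable bundle $\OO(2)\oplus\OO(3)$ on $\PP^2$ has a distinguished variety whose dynamic local index does not lie in $\GW(k)$. For $k=\mathbb R$ this index also depends on the general deformation.
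\end{proposition}

\begin{proof}
Near $p=(0:0:1)$ the section is $(x^2,xy)$. The whole fiber of the bundle over $p$ is a component of the normal cone, so $p$ is a distinguished variety. We choose the orientation so that this chart and trivialization are compatible with it. Consider a deformation $(x^2+ta+\cdots,\ xy+tb+\cdots)$ with $a(p)\ne0$. By Hensel's lemma exactly two geometric zeros tend to $p$. They are defined over $K=k((t))\bigl(\sqrt{-a(p)t}\bigr)$, and to leading order $x=\pm\sqrt{-a(p)t}$. The Jacobian determinant at these zeros is $2x^2$ to leading order. So the dynamic index is
\[\Tr_{K/k((t))}\q2=\q1+\q{-a(p)t}.\]
Its second residue is $\q{-a(p)}$. This is nonzero in the Witt ring, and for $k=\mathbb R$ it depends on the sign of $a(p)$.
\end{proof}

\section{The lines on a smooth quintic threefold}

Let $Q=\{f=0\}\subset\PP^4$ be a smooth quintic threefold and let $G=\Gr(2,5)$. The scheme of lines $F\subset G$ is the zero scheme of the section $\sigma_f$ of $\mathcal E=\Sym^5\mathcal S^*$. It has the obstruction theory
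\[E^\vee=[\,T_G|_F\xrightarrow{d\sigma_f}\mathcal E|_F\,],\]
which is oriented by the relative orientation of $\mathcal E$ in \cite[\S2.1]{Pa}.

\begin{proof}[Proof of Corollary~\ref{cor:lines}]
Let $p:\mathcal L\to F$ be the universal line, and let $N$ and $N'$ be its normal bundles in $F\times Q$ and $F\times\PP^4$. Since $Q$ is smooth, there is an exact sequence
\[0\to N\to N'\xrightarrow{df}\OO(5)\to0.\]
Applying $Rp_*$ identifies $E^\vee$ with $Rp_*N$. The equation $f$ trivializes $\omega_Q$ by the Poincar\'e residue, so adjunction gives $\det N\cong\omega_p$. The alternating pairing $N\otimes N\to\omega_p$ and Serre duality give a nondegenerate alternating pairing $E^\vee\otimes E^\vee\to\OO_F[-1]$. After a shift, this is a symmetric isomorphism $E\cong E^\vee[1]$.

So Theorem~\ref{thm:main} applies. The virtual degree of $F$ is the $\A^1$-Euler number of $\mathcal E$, which is $1445\q1+1430\q{-1}$ by \cite{Le19,Pa}. Let $l$ be a simple isolated line. After extending scalars to $k(l)$, part (3) of the theorem identifies $\nu_F(l)$ with the local index of $\sigma_f$. This is the type of $l$ by \cite[Theorem 1.2]{Pa}.
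\end{proof}

\subsection{The Fermat quintic}

Over $\bar k$, the scheme of lines on the Fermat quintic is supported on $50$ smooth curves $W_i$ of genus $6$, each of multiplicity $2$. These curves cross in pairs at $375$ points, with $15$ crossings on each curve. The distinguished varieties are the curves and the crossings \cite{AK,CK}.

\begin{proposition}
For the Fermat quintic, $\nu_F=\q1$ at the crossings and $\nu_F=-\HH$ at all other points.
\end{proposition}

\begin{proof}
At a generic point of $F$ the local ring has length $2$. So the ideal of $F$ is generated there by a regular sequence of the form $z^2,x_1,\dots,x_4$. The coefficient of the cone is the local degree of this sequence, which is $\HH$. Let $n(l)$ be the number of curves $W_i$ through $l$. A multiple of $\HH$ is determined by its rank, so the part of $\Lambda_F$ with these coefficients is the cycle $\CC(-n\HH)$.

What remains of $\Lambda_F$ is supported on the fibers over the crossings. By (C2) it has a constant coefficient $c_l\in\GW(k(l))$ on the fiber over $l$. Thus
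\[\nu_F=-n\HH+\sum_lc_l1_l.\]
By Lemma~\ref{lem:cone} we can compute $c_l$ from the cone in $\mathcal E$, which is the specialization of the graph of $\sigma_f/t$. Extend scalars to $k(l)$ and intersect with $-\sigma_g$ for a general quintic form $g$. The value of this section at $l$ avoids the other components of the cone, and specialization commutes with Gysin maps. So $c_l$ is the specialization of the sum of the local indices of the zeros of $\sigma_f+t\sigma_g$ which tend to $l$. Pauli computes this sum to be $2\HH+\q1$ \cite[\S6.1]{Pa}. As $n(l)=2$, we get $\nu_F(l)=\q1$.
\end{proof}

The complement of the crossings has topological Euler characteristic $50(-10-15)=-1250$, so it contributes $1250\,\HH$. The crossings form $15$ copies of $\Spec k[x,y]/(x^5-1,y^5-1)$, and each copy has trace form $(\q5+2\HH)^2=\q1+12\HH$. Altogether,
\[\int_F\nu_F\,d\chi=1250\,\HH+15(\q1+12\HH)=1445\q1+1430\q{-1}.\]

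\begin{thebibliography}{ABOWZ}\small
\bibitem[AKMW]{AKMW} D.~Abramovich, K.~Karu, K.~Matsuki, J.~W\l odarczyk, Torification and factorization of birational maps, \emph{J. Amer. Math. Soc.} 15 (2002).
\bibitem[AK]{AK} A.~Albano, S.~Katz, Lines on the Fermat quintic threefold and the infinitesimal generalized Hodge conjecture, \emph{Trans. Amer. Math. Soc.} 324 (1991).
\bibitem[Al]{Al} P.~Aluffi, Limits of Chow groups, and a new construction of Chern--Schwartz--MacPherson classes, \emph{Pure Appl. Math. Q.} 2 (2006).
\bibitem[ABOWZ]{ABOWZ} N.~Arcila-Maya, C.~Bethea, M.~Opie, K.~Wickelgren, I.~Zakharevich, Compactly supported $\A^1$-Euler characteristic and the Hochschild complex, \emph{Topology Appl.} 316 (2022).
\bibitem[Az]{Az} R.~Azouri, Motivic characteristic classes for singular schemes, arXiv:2208.14440.
\bibitem[BW1]{BW1} T.~Bachmann, K.~Wickelgren, $\A^1$-Euler classes: six functors formalisms, dualities, integrality and linear subspaces of complete intersections, arXiv:2002.01848.
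\bibitem[BW2]{BW2} T.~Bachmann, K.~Wickelgren, On quadratically enriched excess and residual intersections, arXiv:2112.05960.
\bibitem[Be]{Be} K.~Behrend, Donaldson--Thomas type invariants via microlocal geometry, \emph{Ann. of Math.} 170 (2009).
\bibitem[BF97]{BF97} K.~Behrend, B.~Fantechi, The intrinsic normal cone, \emph{Invent. Math.} 128 (1997).
\bibitem[BF08]{BF08} K.~Behrend, B.~Fantechi, Symmetric obstruction theories and Hilbert schemes of points on threefolds, \emph{Algebra Number Theory} 2 (2008).
\bibitem[CK]{CK} H.~Clemens, H.~Kley, Counting curves that move with threefolds, \emph{J. Algebraic Geom.} 9 (2000).
\bibitem[DJK]{DJK} F.~D\'eglise, F.~Jin, A.~Khan, Fundamental classes in motivic homotopy theory, \emph{J. Eur. Math. Soc.} 23 (2021).
\bibitem[EW]{EW} F.~Espreafico, J.~Walcher, On motivic and arithmetic refinements of Donaldson--Thomas invariants, arXiv:2307.03655.
\bibitem[Fa]{Fa} J.~Fasel, Lectures on Chow--Witt groups, \emph{Contemp. Math.} 745 (2020).
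\bibitem[Fe]{Fe} N.~Feld, Milnor--Witt cycle modules, \emph{J. Pure Appl. Algebra} 224 (2020).
\bibitem[Gi]{Gi} V.~Ginzburg, Characteristic varieties and vanishing cycles, \emph{Invent. Math.} 84 (1986).
\bibitem[JSY]{JSY} F.~Jin, P.~Sun, E.~Yang, The pro-Chern--Schwartz--MacPherson class in Borel--Moore motivic homology, preprint (2022).
\bibitem[Ka]{Ka} M.~Kashiwara, Index theorem for constructible sheaves, \emph{Ast\'erisque} 130 (1985).
\bibitem[Ke]{Ke} G.~Kennedy, MacPherson's Chern classes of singular algebraic varieties, \emph{Comm. Algebra} 18 (1990).
\bibitem[Le19]{Le19} M.~Levine, Motivic Euler characteristics and Witt-valued characteristic classes, \emph{Nagoya Math. J.} 236 (2019).
\bibitem[Le20]{Le20} M.~Levine, Aspects of enumerative geometry with quadratic forms, \emph{Doc. Math.} 25 (2020).
\bibitem[Le21]{Le21} M.~Levine, The intrinsic stable normal cone, \emph{Algebr. Geom.} 8 (2021).
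\bibitem[LV]{LV} M.~Levine, A.~Viergever, Quadratic Donaldson--Thomas invariants for $(\PP^1)^3$ and some other smooth proper toric threefolds, arXiv:2503.14420.
\bibitem[Mac]{Mac} R.~MacPherson, Chern classes for singular algebraic varieties, \emph{Ann. of Math.} 100 (1974).
\bibitem[Pa]{Pa} S.~Pauli, Quadratic types and the dynamic Euler number of lines on a quintic threefold, arXiv:2006.12089.
\bibitem[Pe]{Pe} H.~Pennaneac'h, Algebraically constructible chains, \emph{Ann. Inst. Fourier} 51 (2001).
\bibitem[SV]{SV} W.~Schmid, K.~Vilonen, Characteristic cycles of constructible sheaves, \emph{Invent. Math.} 124 (1996).
\end{thebibliography}

\end{document}
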